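\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\bf\Large Sharp multiplicity bounds for covering large-dimensional Euclidean spaces by translates of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s and Rogers showed that translates of any convex body can cover $\R^n$ with no point covered more than $(\me+o(1))n\ln n$ times. For the Euclidean ball, Bukh, Gao, Liu, Pikhurko and Sun obtained density $(1/2+o(1))n\ln n$ together with multiplicity $(1.79556...+o(1))n\ln n$.

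We prove that every convex body $K$ has a covering of density at most $(1+o(1))\Phi(K)$ and multiplicity at most $(\me+o(1))\Phi(K)$, where $\Phi(K)$ is given by the volume of the polar projection body of $K$. This lowers the constant $1.79556...$ to $\me/2=1.35914...$, and extends the result from the ball to all bodies of volume ratio $n^{o(1)}$.

We also show that the theorem is best possible among all coverings, random or not. There are bodies within a factor $1+o(1)$ of the ball for which every covering has multiplicity at least $(\me/2-o(1))n\ln n$, and bodies for which it is at least $(\me-o(1))n\ln n$. In particular, the constant $\me$ of Erd\H{o}s and Rogers is optimal.
\end{abstract}

\section{Introduction}

By a theorem of Rogers~\cite{Rog57}, translates of any convex body can be arranged to cover $\R^n$ with density at most $(1+o(1))n\ln n$. Erd\H{o}s and Rogers~\cite{ER} achieved this density with no point covered more than $(\me+o(1))n\ln n$ times. For the Euclidean ball, Dumer~\cite{Dum} halved the density. Bukh, Gao, Liu, Pikhurko and Sun~\cite[Theorem~1.1]{BGLPS} then attained Dumer's density with multiplicity at most $(1.79556...+o(1))n\ln n$.

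In the other direction, Coxeter, Few and Rogers~\cite{CFR} proved that ball coverings have density $\Omega(n)$. Bodies that require density at least $cn\ln n$, for an absolute constant $c>0$, were found recently by Li and Liu~\cite{LL} for lattice coverings and by OpenAI~\cite{OAI} for arbitrary coverings by translates. The latter result shows that the Erd\H{o}s--Rogers bound has the right order of magnitude. It does not decide whether the factor $\me$ between the bounds for density and multiplicity is necessary.

Our results can be summarised as follows. Theorem~\ref{THM:main} extends the theorem of~\cite{BGLPS} to every convex body, with a bound that depends on the body. For the ball it gives the constant $\me/2$. Theorem~\ref{THM:poisson} shows that, for each body, this bound is what random periodic coverings achieve. Theorem~\ref{THM:lower}, which takes most of the work, gives bodies for which no covering of any kind does better. Some of these bodies are almost Euclidean balls.

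We now give the definitions. Write $\|\cdot\|$ for the Euclidean norm, $B^n_r$ for the ball of radius $r$ about the origin, and $\nu_n\coloneqq\vol(B_1^n)$. For a convex body $K\subseteq\R^n$ and a discrete set $P\subseteq\R^n$, let
\[
\mu_K(P,x)\coloneqq|\{p\in P\colon x\in K+p\}|.
\]
The set $P$ is a \emph{$K$-covering} if $\mu_K(P,x)\ge1$ for all $x$. Its \emph{density} and \emph{multiplicity} are
\[
\vartheta_K(P)\coloneqq\limsup_{R\to\infty}\frac1{(2R)^n}\int_{[-R,R]^n}\mu_K(P,x)\,\mathrm dx
\quad\text{and}\quad
\mu_K(P)\coloneqq\sup_x\mu_K(P,x).
\]

Let $K|z^\perp$ be the orthogonal projection of $K$ along $z$. The formula $|z|_K\coloneqq\|z\|\vol_{n-1}(K|z^\perp)$ defines a norm, whose unit ball $\Pi^*K$ is the \emph{polar projection body} of $K$. Put
\[
\Phi(K)\coloneqq-\ln\big(\vol(K)^{n-1}\vol(\Pi^*K)\big).
\]
This is an affine invariant. The projection inequalities of Petty and Zhang (see~\cite[Section~10.9]{Sch}) say that it is smallest for ellipsoids and largest for simplices, and give
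\begin{equation}\label{equ:range}
\tfrac12n\ln n-O(n)=n\ln\frac{\nu_{n-1}}{\nu_n}=\Phi(B_1^n)\le\Phi(K)\le n\ln n.
\end{equation}
All error terms below refer to $n\to\infty$ and are uniform in $K$.

\begin{theorem}\label{THM:main}
Every convex body $K\subseteq\R^n$ has a $K$-covering $P$ such that
\[
\vartheta_K(P)\le(1+o(1))\,\Phi(K)\quad\text{and}\quad\mu_K(P)\le(\me+o(1))\,\Phi(K).
\]
\end{theorem}

The \emph{volume ratio} $\vr(K)$ is the minimum of $(\vol(K)/\vol(E))^{1/n}$ over ellipsoids $E\subseteq K$. Lemma~\ref{LEMMA:geometry} shows that
\begin{equation}\label{equ:vr}
\Phi(K)\le\Phi(B_1^n)+n\ln\vr(K).
\end{equation}
So every body with $\vr(K)=n^{o(1)}$ has a covering with
\[
\vartheta_K(P)\le\Big(\frac12+o(1)\Big)n\ln n\quad\text{and}\quad\mu_K(P)\le\Big(\frac\me2+o(1)\Big)n\ln n.
\]
This applies to the ball, to the cross-polytope, and to every body within Banach--Mazur distance $n^{o(1)}$ of the ball.

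Following~\cite{BGLPS}, call $\TT=\R^n/\Lambda$ a \emph{packing torus} of a set if the translates of that set by the lattice $\Lambda$ are disjoint. We identify a finite subset of $\TT$ with its periodic extension to $\R^n$.

\begin{theorem}\label{THM:poisson}
Fix $\delta\in(0,1)$ and $M>0$. Let $K\subseteq\R^n$ be a convex body of volume $1$, and let $\TT$ be a packing torus of $K-K$ with $\vol(\TT)\le M^n$. Let $X$ be a Poisson point process on $\TT$ of intensity $\rho$. Each of the following holds with probability $1-o(1)$.
\begin{enumerate}[label=(\roman*)]
\item If $\rho=(1+\delta)\Phi(K)$, then $X$ is a $K$-covering, $\vartheta_K(X)\le(1+2\delta)\Phi(K)$ and $\mu_K(X)\le(\me+3\delta)\Phi(K)$.
\item If $\rho=(1-\delta)\Phi(K)$, then $X$ is not a $K$-covering, and $\mu_K(X)\ge(\me-3\delta)\Phi(K)$.
\end{enumerate}
\end{theorem}

Such a torus exists with $M=9$, by the Minkowski--Hlawka theorem and the Rogers--Shephard bound $\vol(K-K)\le4^n\vol(K)$; see~\cite{RogBook}. Hence part~(i) implies Theorem~\ref{THM:main}. To leading order, part~(ii) contains the lower bounds of~\cite{BGLPS} for general bodies and for the cube.

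Part~(ii) concerns one random construction only. The next theorem concerns all coverings, and it treats the whole range~\eqref{equ:range}.

\begin{theorem}\label{THM:lower}
There is an absolute constant $C$ such that, for all large $n$ and all $\alpha\in[1/2,1]$, some convex body $K\subseteq\R^n$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\vr(K)\le Cn^{\alpha-1/2}$, and so $\Phi(K)\le\alpha n\ln n+O(n)$. If $\alpha=1/2$, then moreover
\[
B_1^n\subseteq K\subseteq(1+C\ln^{-2}n)B_1^n.
\]
\item Every $K$-covering $P$ satisfies $\mu_K(P)\ge\me\alpha\,n\ln n-Cn\ln\ln n$.
\item Every $K$-covering $P$ with $\mu_K(P)\le n^2$ satisfies $\vartheta_K(P)\ge\alpha\,n\ln n-Cn\ln\ln n$.
\end{enumerate}
\end{theorem}

Thus neither constant in Theorem~\ref{THM:main} can be lowered. Writing $\mu(K)$ for the least multiplicity of a $K$-covering, we obtain the following.

\begin{corollary}\label{COR}
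For every fixed $\varepsilon>0$,
\[
\max_{B_1^n\subseteq K\subseteq(1+\varepsilon)B_1^n}\mu(K)=\Big(\frac\me2+o(1)\Big)n\ln n
\quad\text{and}\quad
\max_K\mu(K)=(\me+o(1))\,n\ln n,
\]
where $K$ ranges over convex bodies in $\R^n$.
\end{corollary}

We do not determine $\mu(B_1^n)$ itself. Covering problems are sensitive to changes of relative size $1/n$ in the body, so Theorem~\ref{THM:lower} gives no lower bound for the exact ball. It does show that an argument improving on $\me/2$ for the ball must fail for some bodies within a factor $1+o(1)$ of it.

Section~\ref{SEC:upper} proves Theorem~\ref{THM:poisson}. It uses the two nets of~\cite{Dum,BGLPS}, with two changes: the coarse net is taken in the norm $|\cdot|_K$, and it also controls the upper tail. The link between this norm and overlaps of translates is due to Schmuckenschl\"ager~\cite{Schm}. A related invariant appears in Janson's work~\cite{Jan} on random coverings in fixed dimension. Section~\ref{SEC:lower} proves Theorem~\ref{THM:lower}, whose closest predecessors are~\cite{LL,OAI}. As in~\cite{LL}, the body is random and we take a union bound over arrangements.

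\section{Proof of Theorem~\ref{THM:poisson}}\label{SEC:upper}

If $Y$ is Poisson with mean $\lambda$, then the Chernoff bound gives
\begin{equation}\label{equ:chernoff}
\PP[Y\ge k]\le\me^{-\lambda}(\me\lambda/k)^k\ \ (k\ge\lambda),\qquad
\PP[Y\le k]\le\me^{-\lambda}(\me\lambda/k)^k\ \ (0<k\le\lambda).
\end{equation}
Also, since $k!\le\me k(k/\me)^k$,
\begin{equation}\label{equ:point}
\PP\big[Y=\lfloor\me\lambda\rfloor\big]\ge\frac{\me^{-\lambda}}{\me^2\lambda}\qquad(\lambda\ge1).
\end{equation}
So the values $0$ and $\lfloor\me\lambda\rfloor$ are about equally likely. This is the source of the factor $\me$ in all our results.

\begin{lemma}\label{LEMMA:geometry}
Let $K\subseteq\R^n$ be a convex body of volume $1$. Then
\begin{equation}\label{equ:overlap}
1-|z|_K\le\vol(K\cap(K+z))\le\me^{-|z|_K}\quad\text{for all }z\in\R^n.
\end{equation}
In particular, $\Pi^*K\subseteq K-K$. Moreover,~\eqref{equ:vr} holds.
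\end{lemma}

\begin{proof}
For $t\ge0$ let $f(t)\coloneqq\vol(K\cap(K+tz))$. If $c(y)$ is the length of the chord of $K$ above $y\in K|z^\perp$, then $f(t)=\int\max\{c(y)-t\|z\|,0\}\,\mathrm dy$. Hence $f(1)\ge1-|z|_K$, and the right derivative of $f$ at $0$ is $-|z|_K$. By the Brunn--Minkowski inequality $f$ is log-concave, which gives the upper bound.

For~\eqref{equ:vr}, we may assume that the largest ellipsoid in $K$ is $B_r^n$. Then $K$ has surface area at most $n/r$. By Cauchy's formula, the mean of $|z|_K$ over the unit sphere is at most $\nu_{n-1}/(r\nu_n)$. Polar integration and Jensen's inequality give
\[
\vol(\Pi^*K)\ge\nu_n(r\nu_n/\nu_{n-1})^n=\vr(K)^{-n}\,\me^{-\Phi(B_1^n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:poisson}]
Write $\Phi\coloneqq\Phi(K)$ and $N(x)\coloneqq|X\cap(x-K)|$. Since $K$ projects injectively to $\TT$, the variable $N(x)=\mu_K(X,x)$ is Poisson with mean $\rho$. Place the centroid of $K$ at the origin, so that $K-K\subseteq(n+1)K$.

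(i) The density is $|X|/\vol(\TT)$, so its bound follows from Chebyshev's inequality. Put
\[
\tau\coloneqq\me^{-\sqrt{\ln n}},\qquad k_0\coloneqq10n\sqrt{\ln n},\qquad\varepsilon\coloneqq2n^{-2}.
\]
Maximal packings of $\TT$ by translates of $\frac\tau2\Pi^*K$ and of $\frac12n^{-3}(K-K)$ give sets $P_1,P_2$ with
\[
P_1+\tau\Pi^*K=P_2+n^{-3}(K-K)=\TT.
\]
Comparing volumes, $|P_1|\le(2M/\tau)^n\me^\Phi=\me^{(1+o(1))\Phi}$ and $|P_2|\le n^{4n}$.

For each $x_2\in P_2$ fix $x_1\in P_1$ with $x_2\in x_1+\tau\Pi^*K$, and let
\[
S(x_2)\coloneqq\big((x_1-K)\triangle(x_2-K)\big)\cup\big(x_2-((1+\varepsilon)K\setminus(1-\varepsilon)K)\big).
\]
By~\eqref{equ:overlap}, this set has volume at most $2\tau+O(1/n)\le3\tau$. By~\eqref{equ:chernoff}, it contains at least $k_0$ points of $X$ with probability at most
\[
(3\me\tau\rho/k_0)^{k_0}\le\tau^{k_0/2}=n^{-5n}.
\]
So, with probability $1-o(1)$, this happens for no $x_2$.

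Every $x\in\TT$ lies in some $x_2+n^{-3}(K-K)$. Then $x_2-(1-\varepsilon)K\subseteq x-K\subseteq x_2-(1+\varepsilon)K$, and hence
\[
|N(x)-N(x_1)|\le|X\cap S(x_2)|<k_0.
\]
Since $k_0=o(\rho)$,~\eqref{equ:chernoff} gives $\PP[N(x_1)\le k_0]\le\me^{-(1-o(1))\rho}$ and $\PP[N(x_1)\ge\me\rho]\le\me^{-\rho}$. By a union bound over $P_1$, with probability $1-o(1)$ we have $0<N(x)<\me\rho+k_0\le(\me+3\delta)\Phi$ for all $x$.

(ii) Let $Y\subseteq\TT$ be a maximal set whose pairwise distances in the quotient of the norm $|\cdot|_K$ are at least $10\ln n$. Then $|Y|\ge\me^\Phi(10\ln n)^{-n}=\me^{(1-o(1))\Phi}$. Take distinct $x,x'\in Y$. At most one lift of $x-x'$ lies in $K-K$. So, by~\eqref{equ:overlap}, the sets $x-K$ and $x'-K$ overlap in $\TT$ in volume $\theta\le n^{-10}$. For $k\in\{0,\lfloor\me\rho\rfloor\}$,
\[
\PP[N(x)=N(x')=k]\le\me^{-2\rho+\rho\theta}\sum_{j\le k}\frac{(\rho\theta)^j}{j!}\frac{\rho^{2k-2j}}{(k-j)!^2}\le\PP[N(x)=k]^2\,\me^{\rho\theta+k^2\theta/\rho}.
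\]
The last factor is $1+o(1)$, and $|Y|\,\PP[N(x)=k]\to\infty$ by~\eqref{equ:point}. By Chebyshev's inequality, both values of $k$ are attained on $Y$ with probability $1-o(1)$.
\end{proof}

\section{Proof of Theorem~\ref{THM:lower}}\label{SEC:lower}

The body will be a sublevel set of a convex function that is perturbed at random on about $\ln^2n$ small blocks of coordinates. Fixing these coordinates cuts a given arrangement of translates in an arrangement of smaller-dimensional bodies of random sizes. We show that such a slice behaves like the Poisson process in Theorem~\ref{THM:poisson}(ii). A covering may of course depend on the perturbation. We deal with this one block at a time, using the fact that a block carries many more random bits than are needed to describe the relevant part of a covering.

Throughout, $n$ is large. A quantity is \emph{negligible} if it is $O(n^{-C})$ for every constant $C$. We write $a\approx b$ if $a=(1+\varepsilon)b$ with $\varepsilon$ negligible.

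We begin with the probabilistic statement. Its proof combines the Lov\'asz local lemma~\cite[Chapter~5]{AS} with the device, familiar from Poisson approximation~\cite{AGG}, of counting only the first event of each clump.

\begin{lemma}\label{LEMMA:rare}
Let $G$ be a finite graph of maximum degree at most $n^3$. To each vertex assign a subset of a family of independent random bits, so that distinct non-adjacent vertices get disjoint subsets. Let $X$ be a finite set. For each vertex $u$ and each $x\in X$, let $E_{u,x}$ be an event of probability $p_{u,x}$ determined by the bits of $u$. Suppose that, for some negligible $q$,
\begin{itemize}
\item $p_{u,x}\le q$ for all $u,x$, and $\sum_up_{u,x}\le n^5$ for all $x$;
\item for distinct $x,x'$, at most $n^2$ vertices $u$ have $p_{u,x}p_{u,x'}>0$.
\end{itemize}
Let $N_x$ be the number of $u$ for which $E_{u,x}$ occurs. Then there are numbers $\lambda_x\ge0$ such that the following hold for all $\lambda\in[1,n^2/3]$.
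\begin{enumerate}[label=(\roman*)]
\item $\PP[N_x\le\lambda_x-t]\le(\lambda_x+1)/t^2$ for all $x$ and all $t>0$.
\item If $\lambda_x\le\lambda$ for at least $\me^{\lambda+n/2}$ elements $x$, then $\PP[\min_xN_x=0]\ge1-1/n$.
\item If $\lambda\le\lambda_x\le\lfloor\me\lambda\rfloor$ for at least $\me^{\lambda+n/2}$ elements $x$, then $\PP[\max_xN_x\ge\lfloor\me\lambda\rfloor]\ge1-1/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the vertex set $\mathcal V$. First consider any events $E_u$, each determined by the bits of $u$, whose probabilities satisfy $p_u\le2q$ and $\sum_up_u\le2n^5$. Let $E_u^*$ be the event that $E_u$ occurs and $E_v$ fails for every earlier neighbour $v$ of $u$. Put
\[
p_u^*\coloneqq\PP[E_u^*],\qquad\lambda^*\coloneqq\sum_up_u^*,\qquad E_I^*\coloneqq\bigcap_{u\in I}E_u^*,\qquad\overline E_J\coloneqq\bigcap_{u\in J}\overline{E_u}.
\]
Let $\Gamma(I)$ consist of $I$ and its neighbours. Call $I$ \emph{admissible} if its vertices are at pairwise distance at least $7$ in $G$ and all satisfy $p_u^*\ge\sqrt q\,p_u$. Define $A_I\coloneqq E_I^*\cap\overline E_{\mathcal V\setminus\Gamma(I)}$.

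\begin{claim}\label{CLAIM:poisson}
We have $\PP[\overline E_{\mathcal V}]\approx\me^{-\lambda^*}$. If $\lambda^*\ge1$ and $k\le n^2$, then the union of the events $A_I$ over admissible $k$-sets $I$ has probability $\approx\me^{-\lambda^*}(\lambda^*)^k/k!$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CLAIM:poisson}]
The usual induction in the proof of the local lemma gives $\PP[E_u\mid\overline E_J]\le p_u/(1-4qn^3)\le4q$ for all $u$ and $J$. Therefore
\begin{equation}\label{equ:delete}
\PP[\overline E_{J\setminus U}]\approx\PP[\overline E_J]\quad\text{whenever }|U|\le n^{O(1)}.
\end{equation}
If an event $A$ is determined by the bits of a set $U$ of $n^{O(1)}$ vertices, then it is independent of $\overline E_{J\setminus\Gamma(U)}$. So~\eqref{equ:delete} gives $\PP[A\mid\overline E_J]\le2\PP[A]$.

Let $I$ consist of at most $n^2$ vertices at pairwise distance at least $7$, and let $J$ be disjoint from $\Gamma(I)$. Let $J'$ be the set of vertices of $J$ at distance at least $3$ from $I$. Then $\PP[E_I^*\mid\overline E_{J'}]=\prod_{u\in I}p_u^*$. Each $j\in J\setminus J'$ is at distance $2$ from some $u\in I$, and the events $E_j$, $E_u$, $E^*_{I\setminus\{u\}}$ are independent. There are at most $n^6$ such $j$ for each $u$. Hence
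\begin{equation}\label{equ:leaders}
0\le\prod_{u\in I}p_u^*-\frac{\PP[E_I^*\cap\overline E_J]}{\PP[\overline E_{J'}]}\le\sum_{j\in J\setminus J'}2\,\PP[E_I^*\cap E_j]\le4n^6q\sum_{u\in I}p_u\prod_{v\in I\setminus\{u\}}p_v^*.
\end{equation}

Take $I=\{u\}$ and let $J$ be the set of earlier non-neighbours of $u$. By~\eqref{equ:delete} and~\eqref{equ:leaders}, the probability of $E_u$, given that all earlier events fail, differs from $p_u^*$ by a negligible multiple of $p_u$. Multiplying the complementary probabilities over all $u$ gives $\PP[\overline E_{\mathcal V}]\approx\me^{-\lambda^*}$.

For admissible $I$, the right-hand side of~\eqref{equ:leaders} is at most $4n^8\sqrt q\prod_{u\in I}p_u^*$. Thus $\PP[A_I]\approx\me^{-\lambda^*}\prod_{u\in I}p_u^*$. The events $A_I$ are disjoint, since $E_u^*$ and $E_v^*$ exclude each other for adjacent $u,v$. Finally, choosing the vertices of $I$ one at a time shows that
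\[
\big(\lambda^*-2n^5\sqrt q-2kn^{19}q\big)^k\le k!\sum_I\prod_{u\in I}p_u^*\le(\lambda^*)^k.\qedhere
\]
\end{proof}

Now apply this notation to the events $E_{u,x}$ for each $x$, and let $\lambda_x$ be the resulting value of $\lambda^*$. The number of events $E_{u,x}^*$ that occur is at most $N_x$ and has mean $\lambda_x$. Two of these events are disjoint if their vertices are adjacent, and independent if the distance is at least $4$. At distance $2$ or $3$, their intersection has probability at most $p_{u,x}p_{v,x}$. So the variance is at most $\lambda_x+n^{15}q$, and~(i) follows.

Let $Y$ be the set of elements $x$ specified in~(ii) or~(iii), and let $k$ be $0$ or $\lfloor\me\lambda\rfloor$, respectively. Let $A_x$ be the union of the events $A_I$ for $x$ over admissible $k$-sets. It implies $N_x=0$ in case~(ii) and $N_x\ge k$ in case~(iii). The function $t\mapsto\me^{-t}t^k$ increases on $[0,k]$, so Claim~\ref{CLAIM:poisson} and~\eqref{equ:point} give
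\begin{equation}\label{equ:first}
\PP[A_x]\approx\me^{-\lambda_x}\lambda_x^k/k!\ge\me^{-\lambda}n^{-3}\quad\text{for }x\in Y.
\end{equation}

We first discard some elements of $Y$. Let $f_x\coloneqq(\sqrt{p_{u,x}})_{u\in\mathcal V}$, let $D$ be the $0$--$1$ matrix of the relation $\dist_G(u,u')\le3$, and put $\Delta(x,x')\coloneqq\langle Df_x,f_{x'}\rangle$. We have $\|D\|\le n^{10}$, $\|f_x\|^2\le n^5$, and $\langle f_{x'},f_{x''}\rangle\le n^2q$ for $x'\ne x''$. Suppose that some $x$ has $\Delta(x,x')>n^{-6}$ for $n^{50}$ elements $x'$. Summing over them and using Cauchy--Schwarz gives
\[
n^{44}\le n^{12.5}(n^{55}+n^{102}q)^{1/2}\le2n^{40},
\]
a contradiction. So we can greedily choose $Y'\subseteq Y$ with $|Y'|\ge n^{-50}|Y|$ and $\Delta(x,x')\le n^{-6}$ for all distinct $x,x'\in Y'$.

Fix such a pair, write $\Delta\coloneqq\Delta(x,x')$, and consider the events $E_u\coloneqq E_{u,x}\cup E_{u,x'}$. The event $E_u^*$ occurs if $E_{u,x}^*$ occurs and $E_{v,x'}$ fails for all $v\in\Gamma(\{u\})$. It also occurs in the disjoint case with $x$ and $x'$ exchanged. Since $\PP[E_{u,x}\cap E_{v,x'}]\le\sqrt{p_{u,x}p_{v,x'}}$, these events have $\lambda^*\ge\lambda_x+\lambda_{x'}-2\Delta$.

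Let $I$ and $I'$ be admissible $k$-sets for $x$ and $x'$. The pairs in $I\times I'$ at distance at most $3$ form a matching. The matched pairs and the unmatched vertices are at distance at least $4$ from one another, so their starred events are independent. A matched pair $(u,u')$ contributes a probability of at most $\sqrt{p_{u,x}p_{u',x'}}$. If both $A_I$ and $A_{I'}$ occur, then also $E_u$ fails for every $u$ at distance at least $3$ from $I\cup I'$. This last event is independent of the starred ones, and has probability $\approx\me^{-\lambda^*}$ by~\eqref{equ:delete} and Claim~\ref{CLAIM:poisson}.

Summing according to the size $j$ of the matching, we get
\[
\PP[A_x\cap A_{x'}]\le(1+O(n^{-6}))\,\me^{-\lambda_x-\lambda_{x'}}\sum_{j\le k}\frac{\Delta^j}{j!}\frac{(\lambda_x\lambda_{x'})^{k-j}}{(k-j)!^2}\le(1+O(n^{-2}))\,\PP[A_x]\,\PP[A_{x'}].
\]
Here we used $k^2\Delta\le n^{-2}$, and $\lambda_x,\lambda_{x'}\ge1$ when $k>0$. Apply Chebyshev's inequality to $\sum_{x\in Y'}\mathbf 1_{A_x}/\PP[A_x]$. By~\eqref{equ:first}, the probability that no $A_x$ occurs is $O(n^{-2}+n^{53}\me^{-n/2})$, which is less than $1/n$.
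\end{proof}

We turn to the construction of the body. Set
\[
L\coloneqq\lceil\ln^2n\rceil,\qquad d\coloneqq\lfloor n/\ln^4n\rfloor,\qquad m\coloneqq Ld,\qquad\eta\coloneqq\me^{-20},\qquad r\coloneqq\eta\sqrt d.
\]
Let $\mathcal A\subseteq\R^d$ be a maximal set with pairwise distances at least $r$. For $a\in\mathcal A$ and $\omega\in\{0,1\}^{\mathcal A}$, define
\[
\ell_a(y)\coloneqq\tfrac12\|y\|^2-\tfrac12\|y-a\|^2\quad\text{and}\quad\psi_\omega(y)\coloneqq\max_{a\in\mathcal A}\big(\ell_a(y)+\omega_a\big).
\]
The functions $\ell_a$ are affine, so $\psi_\omega$ is convex. Writing $\psi_0$ for the case when all bits are zero, we have
\begin{equation}\label{equ:psi}
\tfrac12\|y\|^2-\tfrac12r^2\le\psi_0(y)\le\tfrac12\|y\|^2\quad\text{and}\quad\psi_0\le\psi_\omega\le\psi_0+1.
\end{equation}
Call $a$ \emph{active} at $y$ if $\ell_a(y)\ge\psi_0(y)-1$. Only the bits of active points affect $\psi_\omega(y)$. An active point lies within distance $2r$ of $y$, and at most $5^d$ points of $\mathcal A$ do so.

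From now on the bits are independent and uniform. The next lemma says that they change a typical value of $\psi_\omega$ by an amount that does not tend to zero with the dimension.

\begin{lemma}\label{LEMMA:block}
There is an absolute constant $c>0$ such that
\[
\int_{\R^d}\big(\EE\,\me^{-\psi_\omega/2}\big)^2\le(1-c)\int_{\R^d}\EE\,\me^{-\psi_\omega}.
\]
\end{lemma}

\begin{proof}
Let $\kappa(y)$ be the number of active points at $y$. The set where $a$ is active is given by the inequalities
\[
\langle y-a,a'-a\rangle\le\tfrac12\|a'-a\|^2+1\qquad(a'\in\mathcal A).
\]
It is therefore contained in the image of the Voronoi cell of $a$ under $y\mapsto y+\theta(y-a)$, where $\theta\coloneqq2/r^2$. For $y$ in that cell we have $\|y-a\|\le r$, and so
\[
\psi_0(y+\theta(y-a))\ge\ell_a(y)+\theta\langle a,y-a\rangle\ge\psi_0(y)-2\|y\|/r-2.
\]
Changing variables and summing over $a$ gives
\[
\int\kappa\,\me^{-\psi_0}\le\me^{2/\eta^2+2}\int\me^{-\psi_0(y)+2\|y\|/r}\,\mathrm dy.
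\]
On $\|y\|\le3\sqrt d$ we have $2\|y\|/r\le6/\eta$. Elsewhere the last integrand is at most $\me^{-\|y\|^2/3}\le\me^{-3d/2-\|y\|^2/6}$, whose integral is at most $(2\pi)^{d/2}\le\int\me^{-\psi_0}$. Thus $\int\kappa\,\me^{-\psi_0}\le C_0\int\me^{-\psi_0}$ for an absolute constant $C_0$.

The difference $\psi_\omega(y)-\psi_0(y)$ equals $1$ with probability at least $1/2$, and equals $0$ with probability at least $2^{-\kappa(y)}$. Hence the variance of $\me^{-\psi_\omega(y)/2}$ is at least $2^{-\kappa(y)-4}\me^{-\psi_0(y)}$. By Jensen's inequality, the integral of this variance is at least $2^{-C_0-4}\int\me^{-\psi_0}$. Since $\psi_0\le\psi_\omega$, we can take $c\coloneqq2^{-C_0-4}$.
\end{proof}

Let $s\coloneqq\lfloor(2\alpha-1)(n-m)\rfloor$ and $g\coloneqq n-m-s$. Write points of $\R^n$ as
\[
u=(y_1,\dots,y_L,v,z)\in(\R^d)^L\times\R^g\times\R^s.
\]
From here on, $\omega=(\omega_1,\dots,\omega_L)$ consists of $L$ independent elements of $\{0,1\}^{\mathcal A}$. Put
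\[
\Psi_\omega(u)\coloneqq\sum_{b=1}^L\psi_{\omega_b}(y_b)+\tfrac12\|v\|^2+\sum_{i=1}^sz_i
\]
if all $z_i\ge0$, and $\Psi_\omega(u)\coloneqq\infty$ otherwise. Define $\Psi_*$ in the same way, with $\frac12\|y_b\|^2$ in place of $\psi_{\omega_b}(y_b)$. By~\eqref{equ:psi},
\begin{equation}\label{equ:Psi}
\Psi_0\le\Psi_\omega\le\Psi_0+L\quad\text{and}\quad\Psi_*-m\le\Psi_\omega\le\Psi_*+m.
\end{equation}

To choose the level, let $Z\coloneqq\EE\int\me^{-\Psi_\omega}$, so that $Z=\int_\R\me^{-t}\,\EE\vol\{\Psi_\omega\le t\}\,\mathrm dt$. By scaling, $\vol\{\Psi_*\le t\}$ is proportional to $t^{(n+s)/2}$ for $t\ge0$, and this exponent lies in $[n/2,n]$. By~\eqref{equ:Psi} and the exponential tail bounds for the Gamma distribution, the values $t\notin[n/4,2n]$ contribute at most $\me^{2m-\Omega(n)}Z=o(Z)$ to the integral. So we can fix $T\in[n/4,2n]$ for which
\begin{equation}\label{equ:level}
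K_\omega\coloneqq\{\Psi_\omega\le T\}\quad\text{and}\quad V\coloneqq\me^TZ\quad\text{satisfy}\quad\EE\vol(K_\omega)\ge\frac V{2n}.
\end{equation}
Each $K_\omega$ is a convex body, and
\[
K_1\coloneqq\{\Psi_0\le T-L\}\subseteq K_\omega\subseteq K_0=\{\Psi_0\le T\}\subseteq[-3n,3n]^n.
\]

Let $p(u)\coloneqq\PP[u\in K_\omega]$. Let $S$ be the set of points of $K_0$ with $\|y_b\|\le\sqrt d/2$ for some $b$. Then
\begin{equation}\label{equ:volumes}
\vol(K_0)\le\me^LV,\qquad\int p\le V,\qquad\int p^2\le(1-c)^LV,\qquad\vol(S)\le\me^{-d/4}V.
\end{equation}
The first two bounds follow from $\mathbf 1_{K_\omega}\le\me^{T-\Psi_\omega}$ and $\int\me^{-\Psi_0}\le\me^LZ$. For the third, use $p\le\EE\,\me^{(T-\Psi_\omega)/2}$ and apply Lemma~\ref{LEMMA:block} in each block. For the fourth, a standard Gaussian vector in $\R^d$ has norm at most $\sqrt d/2$ with probability at most $\me^{-0.3d}$. So~\eqref{equ:psi} gives $\vol(S)\le L\me^{r^2/2-0.3d}\,\me^T\int\me^{-\Psi_0}$, which suffices.

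Next we choose the points at which multiplicities will be inspected. Let $\sigma\coloneqq d/(1000n)$. Let $W$ be a maximal subset of $\{0\}^m\times[0,\sigma]^{g+s}$ in which distinct elements $(0,v,z)$ and $(0,v',z')$ satisfy
\begin{equation}\label{equ:separated}
\tfrac18\|v-v'\|^2+\tfrac12\|z-z'\|_1\ge L.
\end{equation}
A cube of side $1/n$ contains at most one element of $W$, so $|W|\le n^n$. By maximality,
\[
|W|\cdot\nu_g(8L)^{g/2}\cdot\frac{(4L)^s}{s!}\ge\sigma^{g+s}.
\]
Since $\nu_g\le\me^{O(n)}n^{-g/2}$, $s!\ge\me^{-n}n^s$ and $g/2+s=\alpha n-O(m)$, we obtain
\begin{equation}\label{equ:H}
\alpha n\ln n-O(n\ln\ln n)\le H\coloneqq\ln|W|\le n\ln n.
\end{equation}
Let $x^*$ be the point whose $z$-coordinates equal $\sigma$ and whose other coordinates vanish. The $v$-part of a point of $K_0$ has norm at most $\sqrt{5n}$. Therefore
\begin{equation}\label{equ:window}
u+x\in K_0\text{ for some }x\in W\quad\Longrightarrow\quad\Psi_0(u+x^*)\le T+4\sigma n\le T+d/100.
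\end{equation}

For a locally finite set $Q\subseteq\R^n$ and $x\in W$, let $N_x\coloneqq|(Q+x)\cap K_\omega|$. Define $F(Q,\omega)\coloneqq1$ if either $\min_{x\in W}N_x=0$, or
\begin{equation}\label{equ:test}
\max_{x\in W}N_x\ge\me H-4n\quad\text{and}\quad\frac1{|W|}\sum_{x\in W}N_x\ge H-3n.
\end{equation}
Otherwise let $F(Q,\omega)\coloneqq0$. Call $x\in W$ \emph{good} for $Q$ if
\[
\sum_{u\in Q}p(u+x)\le n^5,\qquad\sum_{u\in Q}p(u+x)^2\le(1-c)^{L/2},\qquad(Q+x)\cap S=\emptyset.
\]
The following lemma handles an arrangement that is chosen before the body.

\begin{lemma}\label{LEMMA:fixed}
Suppose that every translate of $Q$ has at most $n^2$ points in $K_1$, and that all but at most $|W|/n$ elements of $W$ are good for $Q$. Then $\EE F(Q,\omega)\ge1-n^{-1/3}$.
\end{lemma}

\begin{proof}
Let $X$ be the set of good elements. Let the vertices of $G$ be those $u\in Q$ with $u+x\in K_0$ for some $x\in X$. Join two vertices if their $b$th blocks are within distance $4r$ for some $b$. Let $E_{u,x}$ be the event $u+x\in K_\omega$. We check the hypotheses of Lemma~\ref{LEMMA:rare}.

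The elements of $W$ vanish on all the blocks. So $E_{u,x}$ is determined by the bits that are active at the blocks of $u$, and non-adjacent vertices use disjoint sets of bits. The bounds on the probabilities hold by the definition of a good element, with the negligible $q\coloneqq(1-c)^{L/4}$.

To bound the degree, fix a vertex $u$ and an index $b$. Consider a vertex $u'$ whose $b$th block is within $4r$ of that of $u$. This block of $u'$ has norm at least $\sqrt d/2$, because $u'+x\in K_0\setminus S$ for some $x\in X$. Translate $u'$ by $x^*$, and subtract the $b$th block of $u$ from its $b$th block. By~\eqref{equ:psi} and~\eqref{equ:window}, the value of $\Psi_0$ at the resulting point is at most
\[
T+d/100-(d/8-r^2/2)+8r^2\le T-L.
\]
The translation does not depend on $u'$, so there are at most $n^2$ such vertices. Hence $G$ has maximum degree at most $Ln^2\le n^3$.

Finally, take distinct $x=(0,v,z)$ and $x'=(0,v',z')$ in $X$. Put $x''\coloneqq(0,\frac{v+v'}2,\min\{z,z'\})$, with the minimum taken coordinatewise. If $u+x$ and $u+x'$ both lie in $K_0$, then by~\eqref{equ:separated},
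\[
\Psi_0(u+x'')=\frac{\Psi_0(u+x)+\Psi_0(u+x')}2-\frac{\|v-v'\|^2}8-\frac{\|z-z'\|_1}2\le T-L.
\]
So there are at most $n^2$ such $u$, and Lemma~\ref{LEMMA:rare} applies.

Put $\lambda\coloneqq H-n$ and $k\coloneqq\lfloor\me\lambda\rfloor$. If $\lambda_x\le\lambda$ for at least $|W|/n$ elements $x\in X$, we are done by Lemma~\ref{LEMMA:rare}(ii). Otherwise $Y\coloneqq\{x\in X\col\lambda_x>\lambda\}$ has size at least $(1-2/n)|W|$.

By Lemma~\ref{LEMMA:rare}(i), each $x\in Y$ has $\PP[N_x\le\lambda-n]\le(\lambda+1)/n^2\le(\ln n)/n$. By Markov's inequality, with probability at least $1-n^{-1/2}\ln n$ this happens for at most $n^{-1/2}|W|$ elements. In that case the second inequality in~\eqref{equ:test} holds.

If some $x\in Y$ has $\lambda_x\ge k$, then part~(i) of that lemma gives $\PP[N_x\le k-n]\le(k+1)/n^2$. If not, part~(iii) applies to $Y$. Since $k-n\ge\me H-4n$, in both cases the first inequality in~\eqref{equ:test} holds with probability $1-O(n^{-1}\ln n)$.
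\end{proof}

We now allow the arrangement to depend on $\omega$. For $0\le b\le L$, let
\[
F_b(Q,\omega)\coloneqq\EE[F(Q,\omega)\mid\omega_1,\dots,\omega_b].
\]
For $b\ge1$, consider the ball of radius $\sqrt d$ about the origin in the $b$th block, viewed as a subspace of $\R^n$. Let $U_b$ be a maximal subset of this ball with pairwise distances at least $5r$. Then $(5\eta)^{-d}\le|U_b|\le\me^{O(d)}$. For $w\in U_b$, the value $F(Q+w,\omega)$ depends only on the points of $Q$ in
\[
\Omega_b\coloneqq K_0-W-U_b.
\]
If $\|w\|\le\sqrt d$, then~\eqref{equ:psi} gives $\psi_0(y+w)\ge\frac14\|y\|^2-d$. Also $\int\me^{d-\|y\|^2/4}\,\mathrm dy\le\me^d2^{d/2}\int\me^{-\psi_0}$. Together with~\eqref{equ:window}, this yields
\begin{equation}\label{equ:Omega}
\vol(\Omega_b)\le\me^{T+d/100}\,\me^d\,2^{d/2}\int\me^{-\Psi_0}\le\me^{2d}V.
\end{equation}

\begin{lemma}\label{LEMMA:uniform}
With probability at least $1-\me^{-n}$, the following holds for every $b\in\{1,\dots,L\}$ and every $Q$ with $|Q\cap\Omega_b|\le\me^{3d}$:
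\begin{equation}\label{equ:uniform}
\bigg|\frac1{|U_b|}\sum_{w\in U_b}\big(F_b(Q+w,\omega)-F_{b-1}(Q+w,\omega)\big)\bigg|\le\frac1n.
\end{equation}
\end{lemma}

\begin{proof}
Fix $b$, the bits $\omega_1,\dots,\omega_{b-1}$, and a set $Q\subseteq\Omega_b$ of size at most $\me^{3d}$. As a function of $\omega_b$, the average in~\eqref{equ:uniform} has mean zero. For $a\in\mathcal A$, let $c_a$ be the proportion of $w\in U_b$ for which the $b$th block of some point of $Q+w$ is within $2r$ of $a$. Flipping the bit of $a$ changes the average by at most $c_a$.

Since $U_b$ is $5r$-separated, $c_a\le|Q|/|U_b|$. Also $\sum_ac_a\le5^d|Q|$. Hence
\[
\sum_ac_a^2\le\me^{6d}(25\eta)^d\le\me^{-10d}.
\]
McDiarmid's inequality~\cite{McD} bounds the probability of a deviation $t$ from the mean by $2\exp(-2t^2/\sum_ac_a^2)$. So~\eqref{equ:uniform} fails for this $Q$ with probability at most $2\exp(-2n^{-2}\me^{10d})$.

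It remains to count the sets $Q$ that need to be considered. Let the \emph{type} of $u\in\R^n$ be the set of all triples $(x,w,\omega')$ with $x\in W$, $w\in U_b$ and $u+x+w\in K_{\omega'}$. Whether~\eqref{equ:uniform} holds depends on $Q$ only through the multiset of the types of its points.

A point belongs to $K_{\omega'}$ exactly when it lies in $[-3n,3n]^n$, has all $z_i\ge0$, and satisfies
\[
\sum_{j=1}^L\ell_{a_j}(y_j)+\tfrac12\|v\|^2+\sum_iz_i\le T-\sum_{j=1}^L\omega'_{j,a_j}\quad\text{for all }a_1,\dots,a_L\in\mathcal A\cap[-4n,4n]^d.
\]
The right-hand side takes only $L+1$ values. So the type of $u$ is determined by the signs of $h=n^{O(n)}$ functions, each affine in $(u,\|v\|^2)\in\R^{n+1}$. Such functions have at most $(2h+1)^{n+1}=n^{O(n^2)}$ sign patterns. There are therefore at most $\exp(n^3\me^{3d})$ multisets of types. A union bound over them and over $b$ finishes the proof.
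\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:lower}]
By~\eqref{equ:level} and the first bound in~\eqref{equ:volumes}, we have $\vol(K_\omega)\ge V/(4n)$ with probability at least $\me^{-L}/(4n)>\me^{-n}$. Fix an $\omega$ that satisfies both this inequality and the conclusion of Lemma~\ref{LEMMA:uniform}. We show that $K\coloneqq K_\omega$, suitably rescaled, has the required properties.

By~\eqref{equ:Psi},
\[
K\supseteq\{\Psi_*\le n/5\}\supseteq B^{n-s}_{\sqrt{n/5}}\times[0,1/10]^s.
\]
This product contains an ellipsoid of volume $\nu_n(n/5)^{(n-s)/2}20^{-s}\ge\me^{-O(n)}n^{-s/2}$. On the other hand, $\vol(K)\le\me^{T+m}\int\me^{-\Psi_*}=\me^{O(n)}$. So $\vr(K)=O(n^{s/(2n)})=O(n^{\alpha-1/2})$. If $\alpha=1/2$, then $s=0$ and $K$ lies between the balls of radii $\sqrt{2(T-m)}$ and $\sqrt{2(T+m)}$. The ratio of these radii is $1+O(\ln^{-2}n)$, which proves~(i).

Let $P$ be a $K$-covering. For both~(ii) and~(iii), we may assume that $\mu_K(P)\le n^2$. Keep $n$ fixed, let $R$ be sufficiently large, choose $t$ uniformly from $[-R,R]^n$, and put $Q_t\coloneqq t-P$. Below, probabilities and expectations refer to $t$.

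\begin{claim}\label{CLAIM:final}
We have $\EE F(Q_t,\omega)\ge1-3n^{-1/3}$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CLAIM:final}]
Since $\mu_K(P)\le n^2$, a cube of side $2R+O(1)$ contains at most $(1+o(1))(2R)^nn^2/\vol(K)$ points of $P$ as $R\to\infty$. So every Borel function $f\ge0$ supported in $[-4n,4n]^n$ satisfies
\begin{equation}\label{equ:average}
\EE\sum_{u\in Q_t}f(u)\le\frac{2n^2}{\vol(K)}\int f\le\frac{8n^3}V\int f.
\end{equation}
By~\eqref{equ:volumes},~\eqref{equ:average} and Markov's inequality, a given $x\in W$ fails to be good for $Q_t$ with probability at most $9n^{-2}$. Hence, with probability at least $1-9/n$, all but at most $|W|/n$ elements are good. Since $K_1\subseteq K$, every translate of $Q_t$ has at most $n^2$ points in $K_1$. Lemma~\ref{LEMMA:fixed} now gives
\[
\EE F_0(Q_t,\omega)\ge1-2n^{-1/3}.
\]

Fix $b\ge1$. By~\eqref{equ:Omega} and~\eqref{equ:average}, we have $|Q_t\cap\Omega_b|\le\me^{3d}$ with probability at least $1-1/n$. Also $Q_t+w=Q_{t+w}$, and for $w\in U_b$ the total variation distance between $t+w$ and $t$ tends to zero as $R\to\infty$. Averaging~\eqref{equ:uniform} over $t$ therefore gives
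\[
\big|\EE F_b(Q_t,\omega)-\EE F_{b-1}(Q_t,\omega)\big|\le3/n.
\]
The claim follows by summing over $b$, since $F_L=F$.
\end{proof}

For $Q=Q_t$ we have $N_x=\mu_K(P,t+x)$, which is positive because $P$ is a covering. So $F(Q_t,\omega)=1$ means that~\eqref{equ:test} holds. By Claim~\ref{CLAIM:final} this happens for some $t$, and hence
\[
\mu_K(P)\ge\me H-4n.
\]
Averaging the second inequality in~\eqref{equ:test} over $t$ and letting $R\to\infty$ gives
\[
\vartheta_K(P)\ge(1-3n^{-1/3})(H-3n)\ge H-4n.
\]
In view of~\eqref{equ:H}, this proves~(ii) and~(iii).
\end{proof}

\end{document}
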